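\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title[Graphs determined by a finite ball]{Which transitive graphs of polynomial growth are determined by a finite ball?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We show that every vertex-transitive graph of polynomial growth is
  local-to-global rigid, that it has a transitive virtually nilpotent group
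  of automorphisms with finite stabilisers, and that any two uniform
  lattices in its automorphism group are commensurable up to conjugation.
  Local-to-global rigidity and commensurability also hold for all Cayley
  graphs of virtually polycyclic groups. It follows that isomorphism of
  such Cayley graphs is decidable, and that a grid has only finitely many
  symmetrical extensions by a given finite graph.
\end{abstract}

\maketitle

\section{Introduction}

How much of a group survives when the labels on its Cayley graph are
erased? L\"oh proved that an isomorphism between Cayley graphs of finitely
generated Abelian groups is affine modulo torsion~\cite{loeh}, and Morris,
Morris and Verret extended this to nilpotent groups~\cite{mmv}. In the same
spirit, Trofimov showed that the automorphism group of a transitive graph of
polynomial growth becomes discrete and virtually nilpotent once a system of
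finite blocks is collapsed~\cite{trofimov}.

Each of these results discards a compact group of automorphisms. This group
can be uncountable: L\"oh exhibits a Cayley graph of $\Z\times\Z/2$ in which
every coset of the torsion subgroup can be flipped independently. The
present article is about the discarded part. We obtain rigidity theorems for
the graphs themselves, with nothing collapsed.

Graphs are simple, connected and locally finite. The ball $B_X(x,r)$ is
regarded as an induced subgraph of $X$ with root $x$.

\begin{defi}[lattice, polycyclic type]
  A graph $X$ is \emph{quasi-transitive} if $\Aut(X)$ has finitely many
  orbits of vertices. A \emph{lattice} of $X$ is a subgroup of $\Aut(X)$
  with finitely many orbits of vertices and with finite vertex stabilisers.
  We say that $X$ is of \emph{polycyclic type} if it is quasi-transitive
  and of polynomial growth, or if it has a virtually polycyclic lattice.
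\end{defi}

In particular, all Cayley graphs of virtually polycyclic groups (with
respect to finite generating sets) are of polycyclic type.

\begin{defi}[local-to-global rigidity]
  A graph $Y$ is \emph{$R$-locally} $X$ if every ball of radius $R$ in $Y$
  is isomorphic to a ball of radius $R$ in $X$. The graph $X$ is
  \emph{local-to-global rigid} if, for some $R$, it covers every graph that
  is $R$-locally $X$.
\end{defi}

Benjamini and Georgakopoulos asked whether Cayley graphs of finitely
presented groups are local-to-global rigid (see~\cite{georgakopoulos,dlst}).
Benjamini and Ellis proved this for the standard grids~\cite{be}. De la
Salle and Tessera proved it for large-scale simply connected transitive
graphs with discrete automorphism group, and hence for all Cayley graphs of
\emph{torsion-free} virtually nilpotent groups; they also found
counterexamples, for instance a Cayley graph of
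$\mathrm{SL}_4(\Z)$~\cite{dlst}. Their positive theorem does not apply to
Abelian groups with torsion, because of flips as above. We remove both the
torsion-freeness and the assumption that the graph is a Cayley graph:

\begin{thm}[local-to-global rigidity]\label{thm:lg}
  Every graph $X$ of polycyclic type is local-to-global rigid. More
  precisely, for every $r\geq1$ there is an $R$ with the following
  property: if $Y$ is $R$-locally $X$, then there is a covering
  $p\colon X\to Y$ that maps each $B_X(x,r)$ isomorphically onto
  $B_Y(p(x),r)$.
\end{thm}

Trofimov's theorem provides a nilpotent group acting on a quotient of the
graph, but it does not say that this group lifts. Seifter and Trofimov
proved that a quasi-transitive graph of quadratic growth carries a cocompact
action of $\Z^2$~\cite{st}; to our knowledge the case of higher degree of
growth was open. Our second theorem settles it. Its three parts are the
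counterparts of the theorems of Leighton and of Bass and Kulkarni for
trees~\cite{leighton,bk}.

\begin{thm}[lattice rigidity]\label{thm:lat}
  Let $X$ be a graph of polycyclic type and let $E$ be a finite set of
  vertices.
  \begin{enumerate}
  \item The graph $X$ has a lattice that acts freely. All lattices of $X$
    are virtually polycyclic, and they are virtually nilpotent if $X$ has
    polynomial growth.
  \item If $\Gamma$ and $\Gamma'$ are lattices of $X$, then there is a
    $k\in\Aut(X)$ fixing $E$ pointwise such that $k\Gamma k^{-1}$ and
    $\Gamma'$ generate a lattice.
  \item If $\Gamma$ is a lattice and $g_1,\dots,g_n\in\Aut(X)$, then some
    lattice containing $\Gamma$ has elements that agree on $E$ with
    $g_1,\dots,g_n$. In particular, some lattice has the same orbits of
    vertices as $\Aut(X)$.
  \end{enumerate}
\end{thm}

Part~(2) fails already for products of two trees~\cite{bm}. For virtually
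nilpotent groups, its analogue modulo a compact normal subgroup is a
consequence of Trofimov's theorem; compare the graphically discrete groups
of~\cite{mssw}.

Both proofs treat the discarded compact group as a \emph{group shift}, that
is, a closed shift-invariant group of configurations with values in a finite
group. We use ideas of Kitchens and Schmidt~\cite{ks,schmidt}, who showed
that group shifts are of finite type and that, over $\Z^d$, their periodic
points are dense. What is needed here are the corresponding statements in
non-Abelian cohomology: locally trivial torsors under a group shift are
trivial (Proposition~\ref{prop:patch}), and the relevant extensions split
virtually, in an essentially unique way (Proposition~\ref{prop:split}). The
continuation of charts in Section~\ref{sec:lg} adapts the argument of de la
Salle and Tessera.

As a first consequence, L\"oh's rigidity theorem gets a complement that sees
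the torsion, and her classification problem is answered for all virtually
polycyclic groups:

\begin{cor}[isomorphic Cayley graphs]\label{cor:cay}
  Let $G$ be a virtually polycyclic group and let $G'$ be a finitely
  generated group.
  \begin{enumerate}
  \item Every isomorphism $\Cay(G,S)\to\Cay(G',S')$ is a pointwise limit of
    isomorphisms $\psi$ that are \emph{virtually affine}: there is an
    isomorphism $\theta\colon G_0\to G_0'$ between subgroups of finite index
    with $\psi(hg)=\theta(h)\psi(g)$ for all $h\in G_0$ and $g\in G$.
  \item The groups $G$ and $G'$ admit isomorphic Cayley graphs if and only
    if they embed in a group $H$ that has a finite subgroup $F$ with
    $H=GF=G'F$ and $G\cap F=G'\cap F=1$.
  \end{enumerate}
\end{cor}

A \emph{periodic graph} over a group $\Gamma$ is a graph with vertex set
$\Gamma\times D$, where $D$ is finite, that is invariant under left
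multiplication. It is specified by $\Gamma$, $D$ and finitely many
representatives of the orbits of edges. Cayley graphs are examples, and so
are the nets of crystallography.

\begin{cor}[isomorphism problem]\label{cor:alg}
  There is an algorithm that decides whether two periodic graphs over
  virtually polycyclic groups, given by finite presentations, are
  isomorphic.
\end{cor}

A \emph{symmetrical $q$-extension} of the grid $\Z^d$ is a graph with a
transitive group of automorphisms that preserves a partition into blocks of
size $q$ whose quotient graph is the grid. Whether there are only finitely
many of these is a question studied by Neganova and Trofimov, who settled
several special cases~\cite{nt}. The last part of the next corollary answers
it in general.

\begin{cor}[finiteness]\label{cor:fin}
  Let $\mathcal X(C,d)$ be the set of isomorphism classes of
  vertex-transitive graphs with $|B(x,n)|\leq Cn^d$ for all $n\geq1$.
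  \begin{enumerate}
  \item Every member of $\mathcal X(C,d)$ covers finite vertex-transitive
    graphs by maps that are isomorphisms on arbitrarily large balls.
  \item There is a finite subset of $\mathcal X(C,d)$ such that every member
    of $\mathcal X(C,d)$ is covered by a member of this subset.
  \item Only finitely many members satisfy
    $\liminf_{n\to\infty}|B(x,n)|/n^d>0$.
  \item For all $d$ and $q$, the grid $\Z^d$ has only finitely many
    symmetrical $q$-extensions up to isomorphism.
  \end{enumerate}
\end{cor}

Our results concern isomorphisms and coverings. They do not address
quasi-isometric rigidity, which L\"oh mentions as a more distant goal.

Section~\ref{sec:kernel} develops the tools concerning the compact kernel.
Theorem~\ref{thm:lat} is proved in Section~\ref{sec:lat} and
Theorem~\ref{thm:lg} in Section~\ref{sec:lg}. The corollaries are derived in
Section~\ref{sec:cor}.

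\section{The compact kernel of a graph of polycyclic type}\label{sec:kernel}

Section~\ref{subsec:basic} produces the compact kernel, and
Section~\ref{subsec:series} decomposes it into simple layers. In
Section~\ref{subsec:sections} we lift finite index subgroups through these
layers, and Section~\ref{subsec:patch} explains how to patch local elements
of a group shift.

\subsection{Automorphism groups and polycyclic groups}\label{subsec:basic}

With the topology of pointwise convergence, $\Aut(X)$ is totally
disconnected and locally compact. Vertex stabilisers are compact and open,
and a closed subgroup is compact if and only if its orbits are finite.

We use the following standard properties of virtually polycyclic
groups~\cite{segal}. They are finitely presented and residually finite, and
all their subgroups are closed in the profinite topology. They have a
poly-$\Z$ subgroup of finite index, a largest finite normal subgroup, and
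only finitely many conjugacy classes of finite subgroups. The class is closed
under subgroups, quotients and extensions. In addition we need three
theorems:
\begin{itemize}
\item (Trofimov~\cite{trofimov}) A vertex-transitive graph $Z$ of polynomial
  growth has an $\Aut(Z)$-invariant partition into finite sets such that the
  permutation group induced on the parts is finitely generated, virtually
  nilpotent, and has finite stabilisers.
\item (Hall~\cite{hall}; Jategaonkar~\cite{jat}, Roseblade~\cite{rose}) If
  $\Lambda$ is polycyclic, then every finitely generated
  $\Z[\Lambda]$-module is Noetherian, and its submodules of finite index
  have trivial intersection.
\item (Shalom--Willis~\cite{sw}, Willis~\cite{willis}) A polycyclic subgroup
  of a totally disconnected locally compact group has a finite index
  subgroup $\Gamma$ that is flat. In particular, $[\Gamma,\Gamma]$
  normalises a compact open subgroup.
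\end{itemize}
The third theorem is not needed for graphs of polynomial growth. We do not
claim the next proposition as new (compare~\cite{trofimov,dymarz,mssw}).

\begin{prop}[the compact kernel]\label{prop:kernel}
  If $X$ is of polycyclic type, then $\A:=\Aut(X)$ has a compact open normal
  subgroup $K$ such that $Q:=\A/K$ is virtually polycyclic. If $X$ has
  polynomial growth, then $Q$ can be taken to be virtually nilpotent.
\end{prop}
\begin{proof}
  Suppose first that $X$ has polynomial growth. Joining sufficiently close
  points of one $\A$-orbit yields a vertex-transitive graph $Z$ of
  polynomial growth. Let $K$ be the kernel of the action of $\A$ on
  Trofimov's partition of $Z$. It is closed and has finite orbits, so it is
  compact. It has finite index in the stabiliser of a part, so it is open.
  The quotient embeds in a finitely generated virtually nilpotent group.

  Now let $\Gamma$ be a virtually polycyclic lattice. After passing to a
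  subgroup of finite index, $\Gamma$ is polycyclic and
  $D:=[\Gamma,\Gamma]$ normalises a compact open subgroup $U$. Put $O:=DU$.
  For $\gamma\in\Gamma$, the group $D\cdot(U\cap\gamma U\gamma^{-1})$ has
  finite index in $O$ and in $\gamma O\gamma^{-1}$. The commensurator $\A_1$
  of $O$ is therefore open and contains $\Gamma$. Hence it has finite index
  in $\A$ and is compactly generated. Every double coset of $O$ in $\A_1$ is
  a finite union of cosets, so $\A_1/O$ is the vertex set of a connected,
  locally finite, $\A_1$-invariant graph $Z$.

  The group $\Gamma$ has finitely many orbits on $Z$. Its normal subgroup
  $D\leq O$ has finite orbits, which are thus of bounded size. The Abelian
  group $\Gamma/D$ acts on $Z/D$ with finitely many orbits, so $Z$ has
  polynomial growth. Let $P$ be the kernel of the action of $\A_1$ on
  Trofimov's partition of $Z$. It is closed, and $P\cap O$ has finite index
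  both in $P$ and in $O$. In particular $P$ is open.

  The compact open subgroup $P\cap U$ is normalised by $P\cap O$, so it has
  finitely many conjugates in $P$. Their intersection $U'$ is compact, open
  and normal in $P$, and $P/U'$ is virtually polycyclic because $O/U$ is
  polycyclic. The preimage of the largest finite normal subgroup of $P/U'$
  is the largest compact normal subgroup of $P$. It is open and normal in
  $\A_1$. Let $K$ be the intersection of its finitely many
  $\A$-conjugates. The image of $\Gamma$ has finite index in $\A/K$, which
  proves the claim.
\end{proof}

For the rest of the article we fix such a $K$ and write
$\pi\colon\A\to Q$ for the projection. The $K$-orbits are called
\emph{blocks}. They are finite, and $Q$ acts on the set of blocks with
finitely many orbits and finite stabilisers.

\subsection{Layers}\label{subsec:series}

\begin{lem}[layers of the kernel]\label{lem:series}
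  There is a series $K=K_0\geq K_1\geq\dots\geq K_l=1$ of closed normal
  subgroups of $\A$ with the following property. For each $i<l$, the group
  $K_{i+1}$ is the intersection of an $\A$-invariant set $\Y_i$ of open
  normal subgroups of $K_i$ such that:
  \begin{enumerate}
  \item the quotients $K_i/M$ with $M\in\Y_i$ are all isomorphic to the same
    finite simple group;
  \item every subgroup of $\A$ whose image in $Q$ has finite index has
    finitely many orbits on $\Y_i$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Suppose that $K_i\neq1$ has been constructed. Choose a block $b$ on which
  $K_i$ acts non-trivially, and let $M\leq K_i$ be the preimage of a maximal
  normal subgroup of the finite group that $K_i$ induces on $b$. Let $\Y_i$
  be the set of $\A$-conjugates of $M$, and put $K_{i+1}:=\bigcap\Y_i$. Then
  (1) holds. Each member of $\Y_i$ contains the pointwise stabiliser in
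  $K_i$ of some block, and each block accounts for only finitely many
  members. This gives~(2).

  Consider the sum of the orders of the groups induced by $K_i$ on
  representatives of the $\A$-orbits of blocks. It is a positive integer
  that strictly decreases at each step, so the construction terminates.
\end{proof}

\subsection{Virtual sections}\label{subsec:sections}

\begin{defi}[virtual section, rigidly split]
  Let $1\to N\to H\xrightarrow{\pi}\Lambda\to1$ be an extension in which
  $N$ is profinite and $H$ acts continuously on $N$ by conjugation. A
  \emph{virtual section} is a homomorphism $s\colon\Lambda'\to H$, defined
  on a subgroup of finite index, with $\pi\circ s=\id$. Two virtual sections
  are identified if they agree on a subgroup of finite index. The group $H$
  acts on the virtual sections by
  \[ (h\cdot s)(\lambda):=h\,s\bigl(\pi(h)^{-1}\lambda\,\pi(h)\bigr)\,h^{-1}. \]
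  The extension is \emph{rigidly split} if
  \begin{itemize}
  \item[(S1)] there is a virtual section,
  \item[(S2)] $N$ acts transitively on the virtual sections, and
  \item[(S3)] the stabiliser in $N$ of every virtual section is dense in
    $N$.
  \end{itemize}
\end{defi}

\begin{lem}[Abelian layers]\label{lem:ab}
  Let $\Lambda$ be polycyclic, let $M$ be a finitely generated
  $\Fp[\Lambda]$-module, and let $M^*:=\Hom(M,\Fp)$ be its compact dual.
  Then every extension of $\Lambda$ by the module $M^*$ is rigidly split.
\end{lem}
\begin{proof}
  Call an element of $M^*$ \emph{periodic} if its stabiliser has finite
  index. Equivalently, it vanishes on a submodule of finite index, because
  the coinvariants of $M$ under a finite index subgroup are finite. By the
  theorem of Jategaonkar and Roseblade, the periodic elements separate the
  points of $M$. So they are dense in $M^*$, which is~(S3).

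  Next, let $L\leq M$ be a submodule. We claim that every periodic
  $\chi\in L^*$ extends to a periodic element of $M^*$. Indeed, $\chi$
  vanishes on a submodule $L_1$ of finite index in $L$. The module $M/L_1$
  is residually finite and $L/L_1$ is finite, so there is a submodule $M_1$
  of finite index in $M$ with $M_1\cap L=L_1$. Any linear extension of
  $\chi$ from $L/L_1$ to $M/M_1$ is periodic.

  Choose an exact sequence $0\to L\to P\to M\to0$ with $P$ free of finite
  rank. By Hall's theorem $L$ is finitely generated. For every subgroup
  $\Lambda'$ of finite index and all $j>0$ we have
  $H^j(\Lambda';P^*)=H_j(\Lambda';P)^*=0$. The sequence
  $0\to M^*\to P^*\to L^*\to0$ therefore yields isomorphisms
  \[ H^1(\Lambda';M^*)\cong
     \operatorname{coker}\bigl((P^*)^{\Lambda'}\to(L^*)^{\Lambda'}\bigr),
     \qquad
     H^2(\Lambda';M^*)\cong H^1(\Lambda';L^*), \]
  which are compatible with restriction. By the claim, every class in
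  $H^1(\Lambda';M^*)$ vanishes on a smaller subgroup of finite index. This
  is~(S2). Applying the same conclusion to $L$ shows that every class in
  $H^2(\Lambda;M^*)$ vanishes on a subgroup of finite index, which is~(S1).
\end{proof}

\begin{lem}[non-Abelian layers]\label{lem:nonab}
  Let $N=\prod_{y\in\Y}S_y$ be a product of non-Abelian finite simple
  groups, and let $H$ be an extension of a polycyclic group $\Lambda$ by $N$
  that permutes the factors with finitely many orbits. Then this extension
  is rigidly split.
\end{lem}
\begin{proof}
  The action on $\Y$ factors through $\Lambda$; we denote the stabilisers by
  $\Lambda_y$. Subgroups of $\Lambda$ are closed in the profinite topology
  and there are finitely many orbits. This has two consequences. If
  $C_y\leq\Lambda_y$ are subgroups of finite index with
  $C_{\lambda y}=\lambda C_y\lambda^{-1}$, then there is a normal subgroup
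  $\Lambda'$ of finite index with $\Lambda'\cap\Lambda_y\leq C_y$ for all
  $y$. Moreover, $\Lambda'$ can be chosen such that finitely many given
  points of $\Y$ lie in distinct $\Lambda'$-orbits.

  \emph{Ad~(S1):} Choose $\Lambda'$ such that $\Lambda'\cap\Lambda_y$ has
  trivial image in $\operatorname{Out}(S_y)$ for all $y$, and let $H'$ be
  its preimage in $H$. In each $\Lambda'$-orbit fix a point $y_0$ and
  elements $h_y\in H'$ with $h_yy_0=y$. We identify $S_y$ with $S_{y_0}$ by
  means of $h_y$. Under these identifications, the map $S_y\to S_{hy}$
  induced by $h\in H'$ is conjugation by $h_{hy}^{-1}hh_y$, and so it is
  inner. The groups $S_y$ have trivial centre. Hence the coset $hN$ contains
  exactly one element for which all these maps are the identity. These
  elements form a complement to $N$ in $H'$.

  \emph{Ad~(S2):} Let $s$ and $s'$ be virtual sections. After shrinking
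  $\Lambda$, we may assume that both are defined on $\Lambda$ and that
  $s(\Lambda_y)$ and $s'(\Lambda_y)$ centralise $S_y$ for all $y$. We let
  $\Lambda$ act on $N$ through $s$ and write
  $s'(\lambda)=c(\lambda)s(\lambda)$. Then
  \[ c(\lambda\mu)=c(\lambda)\cdot\lambda(c(\mu))
     \qquad\text{and}\qquad c(\mu)_y=1\ \text{ for }\mu\in\Lambda_y. \]
  For orbit representatives $y_0$, the formula
  $n_{\mu y_0}:=c(\mu)_{\mu y_0}$ therefore defines an element $n\in N$.
  Evaluating the cocycle identity at $\lambda\mu y_0$ shows that
  $n=c(\lambda)\cdot\lambda(n)$. So $s'(\lambda)=n\,s(\lambda)\,n^{-1}$.

  \emph{Ad~(S3):} Let $s$ be a virtual section, and prescribe the
  coordinates of an element of $N$ on a finite set $\Y'\subset\Y$. Choose
  $\Lambda'$ in the domain of $s$ such that $s(\Lambda'\cap\Lambda_y)$
  centralises $S_y$ for all $y$, and such that the points of $\Y'$ lie in
  distinct $\Lambda'$-orbits. The prescribed coordinates then extend to an
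  element of $N$ that commutes with $s(\Lambda')$.
\end{proof}

\begin{prop}[rigid splitting]\label{prop:split}
  The extension $1\to K\to\A\to Q\to1$ is rigidly split.
\end{prop}
\begin{proof}
  We show by induction on $i$ that $\A/K_i\to Q$ is rigidly split, where the
  $K_i$ are as in Lemma~\ref{lem:series}. The case $i=0$ is trivial. For the
  step from $i$ to $i+1$, put $N:=K_i/K_{i+1}$.

  Let $\bar s\colon\Lambda\to\A/K_i$ be a virtual section; we may take
  $\Lambda$ to be polycyclic. The preimage $H$ of $\bar s(\Lambda)$ in
  $\A/K_{i+1}$ is an extension of $\Lambda$ by $N$ with finitely many orbits
  on $\Y_i$. Its virtual sections are exactly the lifts of $\bar s$. We
  claim that $H$ is rigidly split.

  If the simple group belonging to $\Y_i$ is $\Z/p$, then $N$ is an
  elementary Abelian pro-$p$ group. The characters whose kernels come from
  $\Y_i$ separate its points, so they span its dual. Thus the dual is a
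  finitely generated $\Fp[\Lambda]$-module and Lemma~\ref{lem:ab} applies.
  Otherwise the quotients $K_i/M$ are non-Abelian simple. Then $K_i$
  surjects onto every finite product of them, so
  $N=\prod_{M\in\Y_i}K_i/M$ by compactness, and Lemma~\ref{lem:nonab}
  applies. This proves the claim.

  Property (S1) for $\A/K_{i+1}$ now follows by lifting some $\bar s$. For
  (S2), we first conjugate one of two given virtual sections so that their
  projections to $\A/K_i$ coincide, and then conjugate by an element of $N$.

  For (S3), let $C$ be the stabiliser in $K/K_{i+1}$ of a virtual section
  $s$ with projection $\bar s$. By the claim, the closure of $C$ contains
  $N$. If the image of $k\in K/K_{i+1}$ in $K/K_i$ fixes $\bar s$, then
  $k\cdot s$ is a lift of $\bar s$, and so $nk\in C$ for some $n\in N$. By
  induction, the image of $C$ in $K/K_i$ is therefore dense. Hence $C$ is
  dense.
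\end{proof}

\subsection{Patching in group shifts}\label{subsec:patch}

\begin{defi}[group shift, window]
  Let $\Gamma$ be a group and let $F$ be a finite group. A \emph{group
  shift} is a closed subgroup $L\leq F^\Gamma$ that is invariant under left
  translation. For $E\subset\Gamma$ we write $L|_E$ for the group of
  restrictions to $E$. A finite set $V\subset\Gamma$ is a \emph{window} for
  $L$ if $L$ contains every $f\in F^\Gamma$ that satisfies
  $f|_{\gamma V}\in L|_{\gamma V}$ for all $\gamma\in\Gamma$.
\end{defi}

A non-trivial poly-$\Z$ group has the form
$\Gamma=\Gamma_0\rtimes\langle t\rangle$, where $\Gamma_0$ is poly-$\Z$ of
smaller Hirsch length. We call $\Gamma_0t^i$ the \emph{level} $i$, and a
finite union of consecutive levels a \emph{slab}. If $\Sigma$ is a slab of
$m$ levels, then $L|_\Sigma$ is a group shift over $\Gamma_0$ with values in
$F^m$. The following lemma is due to Kitchens and
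Schmidt~\cite{ks,schmidt}; we include the short proof.

\begin{lem}[finite type]\label{lem:window}
  Every group shift $L$ over a poly-$\Z$ group has a window.
\end{lem}
\begin{proof}
  We use induction on the Hirsch length, the trivial group being obvious.
  By induction, descending chains of group shifts over $\Gamma_0$ stabilise:
  the intersection of the chain has a window, and the restrictions to this
  window stabilise by compactness. In particular the groups
  \[ L_n:=\{\,k|_{\Gamma_0}\mid k\in L,\ k\text{ is trivial on the levels }
     -n,\dots,-1\,\} \]
  satisfy $L_n=L_m$ for some $m$ and all $n\geq m$.

  Suppose that $f\in F^\Gamma$ agrees with some element of $L$ on every slab
  of $m+1$ levels. If $n\geq m$ and $f$ agrees with $k\in L$ on the levels
  $-n,\dots,-1$, then $(k^{-1}f)|_{\Gamma_0}\in L_m=L_n$. So $f$ also agrees
  with an element of $L$ on the levels $-n,\dots,0$. By translation and
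  induction the same holds on every slab, and $f\in L$ because $L$ is
  closed. Thus a window for the restriction of $L$ to a slab of $m+1$ levels
  is a window for $L$.
\end{proof}

For $F$-valued functions $f$ and $f'$ whose domains contain $E$, we write
``$f\equiv f'$ on $E$'' if $(f^{-1}f')|_E\in L|_E$. This is an equivalence
relation, and it passes to subsets of $E$.

\begin{prop}[patching]\label{prop:patch}
  Let $L\leq F^\Gamma$ be a group shift over a poly-$\Z$ group and let
  $W\subset\Gamma$ be finite. Then there is a finite set $\Omega\supset W$
  with the following property. If functions
  $f_\alpha\colon\alpha\Omega\to F$, for $\alpha\in\Gamma$, satisfy
  \[ f_\alpha\equiv f_\beta\ \text{ on }\alpha\Omega\cap\beta\Omega
     \qquad\text{for all }\alpha,\beta\in\Gamma, \]
  then there is an $f\in F^\Gamma$ with $f\equiv f_\alpha$ on $\alpha W$ for
  all $\alpha\in\Gamma$.
\end{prop}
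\begin{proof}
  We again use induction on the Hirsch length, with trivial base case.
  Choose $m\geq1$ such that the slab $\Sigma$ of the levels $-m,\dots,m$
  contains $W$, and put $\Sigma':=\Sigma\cap t\Sigma$. By
  Lemma~\ref{lem:window}, the group shift $L|_{\Sigma'}$ over $\Gamma_0$ has
  a window, which we view as a finite set $V\subset\Sigma'$. Put
  \[ W':=W\cup V\cup t^{-1}V\subset\Sigma. \]
  The induction hypothesis for $L|_\Sigma$ provides a finite set $\Omega$
  with $W'\subset\Omega\subset\Sigma$ such that the proposition holds on
  $\Sigma$ for the $\Gamma_0$-translates of $W'$ and $\Omega$.

  Let $(f_\alpha)_{\alpha\in\Gamma}$ be as in the statement. By translation
  invariance, for every $n\in\Z$ there is a function
  $g_n\colon t^n\Sigma\to F$ with
  \begin{equation}\label{eq:slab}
    g_n\equiv f_{t^n\gamma}\ \text{ on }t^n\gamma W'
    \qquad\text{for all }\gamma\in\Gamma_0.
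  \end{equation}
  For $\gamma\in\Gamma_0$ and $\gamma':=t^{-1}\gamma t$, the set
  $t^n\gamma V=t^{n+1}\gamma't^{-1}V$ lies both in $t^n\gamma W'$ and in
  $t^{n+1}\gamma'W'$. On this set we therefore have
  \[ g_n\equiv f_{t^n\gamma}\equiv f_{t^{n+1}\gamma'}\equiv g_{n+1}. \]
  Since $V$ is a window, it follows that $g_n\equiv g_{n+1}$ on the whole
  overlap $t^n\Sigma'=t^n\Sigma\cap t^{n+1}\Sigma$.

  Multiplying $g_n$ on the right by an element of $L$
  preserves~\eqref{eq:slab}. Modifying $g_1,g_2,\dots$ and
  $g_{-1},g_{-2},\dots$ successively in this way, we achieve that
  consecutive functions are equal on their overlap. They then combine to a
  function $f\in F^\Gamma$. Every $\alpha\in\Gamma$ has the form
  $t^n\gamma$, so~\eqref{eq:slab} gives the conclusion.
\end{proof}

\section{Proof of lattice rigidity}\label{sec:lat}

\begin{proof}[Proof (of Theorem~\ref{thm:lat})]
  We begin with two observations on the virtual sections of $\A\to Q$.

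  \emph{Lattices and sections.} The image of a virtual section is a lattice,
  because $Q$ acts on the blocks with finitely many orbits and finite
  stabilisers. Conversely, let $\Gamma$ be a lattice. Then $\Gamma\cap K$ is
  finite and $\pi(\Gamma)$ has finite index in $Q$. So $\Gamma$ is virtually
  polycyclic, and it is virtually nilpotent if $Q$ is. A torsion-free
  subgroup of finite index in $\Gamma$ is the image of a virtual section
  $s_\Gamma$. The images of two virtual sections with values in $\Gamma$
  intersect in a subgroup of finite index, so $s_\Gamma$ is the only such
  virtual section. In particular, $\Gamma$ fixes $s_\Gamma$.

  \emph{Stabilisers of sections.} Let $s$ be a virtual section with
  stabiliser $\A_s\leq\A$. By Proposition~\ref{prop:split} we have
  $\A=K\A_s$, and $\A_s\cap K$ is dense in $K$. Hence $\A_s$ is dense in
  $\A$. We claim that any finitely many elements $a_1,\dots,a_n\in\A_s$ lie
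  in a common lattice.

  Choose a normal subgroup $\Lambda$ of finite index in $Q$ on which $s$ and
  all the $a_j\cdot s$ are defined and equal. Then the $a_j$ lie in the
  normaliser $\mathcal N$ of $s(\Lambda)$. For $k\in\mathcal N\cap K$ and
  $\lambda\in\Lambda$, the commutator of $k$ and $s(\lambda)$ lies in
  $K\cap s(\Lambda)=1$. So $k$ is determined by its restriction to a finite
  union of blocks that meets all $s(\Lambda)$-orbits, and
  $\mathcal N\cap K$ is finite. Vertex stabilisers have finite image in $Q$,
  so the vertex stabilisers in $\mathcal N$ are finite. As $\mathcal N$
  contains $s(\Lambda)$, it is a lattice.

  \emph{Ad~1:} By (S1) there is a virtual section, and we may restrict it to
  a torsion-free subgroup. Its image is a lattice that acts freely. The
  remaining assertions were shown in the first observation.

  \emph{Ad~2:} By (S2) and (S3), the elements $k\in K$ with
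  $k\cdot s_\Gamma=s_{\Gamma'}$ form a coset of a dense subgroup of $K$. So
  one of them fixes $E$ pointwise. For this $k$, both $k\Gamma k^{-1}$ and
  $\Gamma'$ fix $s_{\Gamma'}$. They are finitely generated, so by the second
  observation they lie in a common lattice, and hence they generate a
  lattice.

  \emph{Ad~3:} The stabiliser of $s_\Gamma$ is dense, so it contains elements
  that agree on $E$ with $g_1,\dots,g_n$. By the second observation, these
  elements and $\Gamma$ lie in a common lattice. For the last assertion, let
  $E$ be a set of representatives of the $\Gamma$-orbits, and choose the
  $g_j$ such that any two points of $E$ in the same $\A$-orbit are related
  by one of them.
\end{proof}

\section{Proof of local-to-global rigidity}\label{sec:lg}

\begin{proof}[Proof (of Theorem~\ref{thm:lg})]
  By Theorem~\ref{thm:lat}, $X$ has a poly-$\Z$ lattice $\Gamma$. Being
  torsion-free, it acts freely on the set of blocks. Let $D$ be the union of
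  one block from each $\Gamma$-orbit of blocks, and fix $x_0\in D$. The sets
  $\gamma D$ partition the vertex set of $X$ and are $K$-invariant. With
  $F:=\Sym(D)$, we identify $\prod_\gamma\Sym(\gamma D)$ with $F^\Gamma$.
  Conjugation by $\Gamma$ becomes the shift, and $K$ becomes a group shift.

  We choose constants in the following order.
  \begin{itemize}
  \item Let $c$ bound the diameters of the blocks.
  \item Let $r_0$ be such that every automorphism fixing a ball of radius
    $r_0$ pointwise lies in $K$. This is possible because $K$ is open and
    normal and $X$ is quasi-transitive.
  \item Let $\ell$ be such that attaching discs along all closed paths of
    length at most $\ell$ makes $X$ simply connected. This is possible
    because $\Gamma$ is finitely presented.
  \item Let $W\subset\Gamma$ be finite with $1\in W$ and
    $B_X(x,r)\subset WD$ for all $x\in D$. Let $\Omega\supset W$ be the set
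    that Proposition~\ref{prop:patch} provides for $K$ and $W$.
  \item Let $m\geq\max(\ell,r)$ be such that
    $\Omega D\subset B_X(x_0,m/2)$, and put $n:=m+c+r_0$.
  \item Let $R\geq3n$ be such that every isomorphism between two balls of
    radius $R-n$ in $X$ agrees with an automorphism of $X$ on the concentric
    ball of radius $n$. This is possible by K\"onig's lemma and
    quasi-transitivity.
  \end{itemize}
  Let $Y$ be $R$-locally $X$. A \emph{chart at $x$} is an isomorphism from
  $B_X(x,R)$ onto a ball of radius $R$ in $Y$. A chart $\psi$ at $x$ maps
  $B_X(z,R-n)$ isomorphically onto $B_Y(\psi(z),R-n)$ whenever
  $d(x,z)\leq n$. The choice of $R$ therefore yields:
  \begin{itemize}
  \item[($*$)] If $\psi$ and $\psi'$ are charts at $x$ and $x'$ with
    $\psi'(x')\in\psi(B_X(x,n))$, then there is a $g\in\A$ with
    $\psi'=\psi\circ g$ on $B_X(x',n)$.
  \end{itemize}
  The proof has three steps:
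  \begin{enumerate}
  \item We show that charts can be continued uniquely modulo $K$.
  \item We choose a chart at each vertex such that nearby charts differ by
    elements of $K$.
  \item We patch these charts to a covering.
  \end{enumerate}

  \emph{Ad~1 (continuation):} Let $\psi$ and $\psi'$ be charts at $x$ and
  $x'$, where $d(x,x')\leq m$. We write $\psi\sim\psi'$ if
  $\psi'=\psi\circ k$ on $B_X(x',r_0)$ for some $k\in K$. In this case
  ($*$) applies, because $d(x,kx')\leq m+c$. The resulting automorphism $g$
  agrees with $k$ on $B_X(x',r_0)$, and so it lies in $K$. Thus
  $\psi\sim\psi'$ implies the stronger statement that
  \begin{equation}\label{eq:strong}
    \psi'=\psi\circ k\ \text{ on }B_X(x',n)\qquad\text{for some }k\in K.
  \end{equation}
  Elements of $K$ move vertices by at most $c$, and $n=m+c+r_0$.
  Hence~\eqref{eq:strong} shows that $\sim$ is symmetric, and that it is
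  transitive on charts whose centres have mutual distances at most $m$.

  Given a chart $\psi$ at $x$ and a vertex $x'$ with $d(x,x')\leq m$, there
  is a chart $\psi''$ at some vertex $x''$ with $\psi''(x'')=\psi(x')$. By
  ($*$), we have $\psi''=\psi\circ g$ on $B_X(x'',n)$ for some $g\in\A$, and
  $gx''=x'$. Then $\psi''\circ g^{-1}$ is a chart at $x'$ that is equivalent
  to $\psi$.

  \emph{Ad~2 (global choice):} Let $P_x$ be the set of $\sim$-classes of
  charts at $x$. By the first step, $\sim$ defines bijections
  $P_x\to P_{x'}$ for $d(x,x')\leq m$, and these compose correctly within
  every set of diameter at most $m$. Transport along edges thus has trivial
  holonomy around closed paths of length at most $\ell$, and hence around
  all closed paths. Some $P_x$ is non-empty, so we can choose a chart
  $\psi_x$ at every vertex $x$ such that $\psi_x\sim\psi_{x'}$ for adjacent
  vertices. By transitivity along geodesics, $\psi_x\sim\psi_{x'}$ holds
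  whenever $d(x,x')\leq m$.

  \emph{Ad~3 (patching):} For $\alpha\in\Gamma$ we abbreviate
  $\psi_\alpha:=\psi_{\alpha x_0}$. If
  $\alpha\Omega\cap\beta\Omega\neq\emptyset$, then
  $d(\alpha x_0,\beta x_0)\leq m$, and~\eqref{eq:strong} gives a $k\in K$
  with
  \begin{equation}\label{eq:overlap}
    \psi_\beta=\psi_\alpha\circ k\ \text{ on }\beta\Omega D.
  \end{equation}
  Define $j\colon X\to Y$ by $j|_{\gamma D}:=\psi_\gamma|_{\gamma D}$. It is
  injective on each $\gamma D$. For $\gamma\in\alpha\Omega$,
  equation~\eqref{eq:overlap} with $\beta=\gamma$ shows that
  $\psi_\alpha(\gamma D)=j(\gamma D)$. So there is a unique
  $f_\alpha\in\prod_{\gamma\in\alpha\Omega}\Sym(\gamma D)=F^{\alpha\Omega}$
  with $\psi_\alpha=j\circ f_\alpha$ on $\alpha\Omega D$.
  By~\eqref{eq:overlap}, we have $f_\alpha\equiv f_\beta$ on
  $\alpha\Omega\cap\beta\Omega$ with respect to the group shift $K$.

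  Proposition~\ref{prop:patch} now gives an $f\in F^\Gamma$ and elements
  $k_\alpha\in K$ with $f=f_\alpha\circ k_\alpha$ on $\alpha WD$. The map
  $p:=j\circ f$ therefore satisfies
  \[ p=\psi_\alpha\circ k_\alpha\ \text{ on }\alpha WD
     \qquad\text{for all }\alpha\in\Gamma. \]
  Let $x\in\alpha D$. Then $B_X(x,r)\subset\alpha WD$, and $k_\alpha x$ lies
  within distance $m/2$ of the centre of $\psi_\alpha$. Hence $p$ maps
  $B_X(x,r)$ isomorphically onto $B_Y(p(x),r)$. Since $r\geq1$ and $Y$ is
  connected, $p$ is a covering.
\end{proof}

\section{Comparing and counting graphs}\label{sec:cor}

\begin{proof}[Proof (of Corollary~\ref{cor:cay})]
  \emph{Ad~1:} Let $\varphi\colon X:=\Cay(G,S)\to\Cay(G',S')$ be an
  isomorphism, and let $E\subset G$ be finite. Both $G$ and
  $\Gamma':=\varphi^{-1}G'\varphi$ are lattices of $X$. By
  Theorem~\ref{thm:lat}~(2), there is an automorphism $k$ that fixes $E$
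  pointwise and for which $H:=\langle kGk^{-1},\Gamma'\rangle$ is a lattice.
  Both generating subgroups have finite index in $H$, so their intersection
  has finite index in each of them. The isomorphism $\psi:=\varphi\circ k$
  agrees with $\varphi$ on $E$. It is virtually affine, with
  $G_0:=G\cap k^{-1}\Gamma'k$ and $\theta(h):=\psi h\psi^{-1}$.

  \emph{Ad~2:} If the groups admit isomorphic Cayley graphs, take $H$ as
  above and let $F$ be a vertex stabiliser in $H$. The subgroups $kGk^{-1}$
  and $\Gamma'$ act freely and transitively, which gives the required
  factorisations.

  Conversely, suppose that $H$ and $F$ are given. Then $H$ has a finite
  symmetric generating set $T$, and we join distinct cosets $hF$ and $h'F$
  if $h^{-1}h'\in FTF$. This defines a connected, locally finite graph on
  which both $G$ and $G'$ act freely and transitively. So it is a Cayley
  graph of each of them.
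\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor:alg})]
  Let $X$ and $X'$ be periodic over $\Gamma$ and $\Gamma'$. The word problem
  is uniformly solvable in finitely presented residually finite groups, so
  we can compute the balls of both graphs. We run two searches in parallel.

  The first search fixes a vertex $x$ of $X$ and looks for a radius $r$ such
  that $B_X(x,r)$ is isomorphic to no ball of radius $r$ in $X'$. There are
  only finitely many centres to be tested. By K\"onig's lemma, this search
  terminates if and only if $X\not\cong X'$.

  The second search enumerates all isomorphisms
  $\theta\colon\Gamma_0\to\Gamma_0'$ between subgroups of finite index,
  using coset enumeration and Reidemeister--Schreier presentations. It also
  enumerates all $\theta$-equivariant maps between the vertex sets. Such a
  map is determined by its values on finitely many orbit representatives.
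  It is a graph isomorphism if and only if these values form a system of
  orbit representatives and the neighbours of each representative are mapped
  onto the neighbours of its image. Both conditions can be checked. As in the
  previous proof, Theorem~\ref{thm:lat}~(2) shows that this search
  terminates if $X\cong X'$.
\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor:fin})]
  \emph{Ad~1:} By Theorem~\ref{thm:lat}~(3), every $X\in\mathcal X(C,d)$ has
  a transitive lattice. This lattice is residually finite. Given $r\geq1$,
  it thus has a normal subgroup $\Delta$ of finite index whose non-trivial
  elements move one, and hence every, vertex by more than $2r+1$. Then
  $X/\Delta$ is a finite vertex-transitive graph, and the projection is an
  isomorphism on balls of radius $r$.

  \emph{Ad~2:} Vertex-transitivity and the volume bound pass to limits of
  rooted graphs, and the degrees are bounded. So $\mathcal X(C,d)$ is
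  compact in the topology of convergence of balls. By Theorem~\ref{thm:lg},
  each member $X$ has a neighbourhood that consists of graphs covered by
  $X$. Finitely many of these neighbourhoods cover $\mathcal X(C,d)$.

  \emph{Ad~3:} By compactness, it suffices to show that each
  $X\in\mathcal X(C,d)$ has a neighbourhood in which every graph $Y$ with
  $\liminf_n|B_Y(y,n)|/n^d>0$ is isomorphic to $X$.

  The group $Q$ has finitely many conjugacy classes of finite subgroups, and
  $K$ is compact. Hence there is an $r_1$ such that every finite subgroup of
  $\Aut(X)$ has an orbit of diameter at most $r_1$. Let $\ell$ be as in
  Section~\ref{sec:lg}. We apply Theorem~\ref{thm:lg} with
  $r:=\max(r_1,\ell,1)$. For $Y$ sufficiently close to $X$, we obtain a
  covering $p\colon X\to Y$ that is an isomorphism on balls of radius $r$.

  After attaching discs to both graphs along the closed paths of length at
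  most $\ell$, the map $p$ becomes a universal covering. So $Y=X/\Delta$ for
  a group $\Delta\leq\Aut(X)$ that acts freely. Fix a vertex $x$. Every
  vertex of $B_Y(p(x),n)$ has at least $|\Delta x\cap B_X(x,n)|$ preimages
  in $B_X(x,2n)$. Therefore
  \[ |B_Y(p(x),n)|\cdot|\Delta x\cap B_X(x,n)|\leq C\cdot(2n)^d. \]
  The lower bound on the growth of $Y$ forces $\Delta$ to be finite. Then
  $\Delta$ has an orbit of diameter at most $r$. The map $p$ is both
  constant and injective on this orbit, so the orbit is a single point.
  Hence $\Delta=1$ and $Y\cong X$.

  \emph{Ad~4:} Let $X$ be a symmetrical $q$-extension of $\Z^d$. The
  projection to the grid does not increase distances, so
  $|B_X(x,n)|\leq q\cdot(3n)^d$ for $n\geq1$. The fibres of the projection
  all have the same finite diameter, and adjacent fibres are joined by an
  edge. Hence $\liminf_n|B_X(x,n)|/n^d>0$, and part~(3) applies with
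  $C=3^dq$.
\end{proof}

The radius $R$ in Theorem~\ref{thm:lg} and the indices in
Theorem~\ref{thm:lat} come from chain conditions and compactness, so our
proofs give no estimates for them.

\begin{problem}
  For a Cayley graph of a finitely generated Abelian group, bound the
  smallest radius that witnesses local-to-global rigidity in terms of the
  rank, the order of the torsion subgroup and the size of the generators.
\end{problem}

\begin{thebibliography}{99}

\bibitem{bk} H.~Bass, R.~Kulkarni. Uniform tree lattices.
  \emph{J. Amer. Math. Soc.} 3 (1990).

\bibitem{be} I.~Benjamini, D.~Ellis. On the structure of graphs which are
  locally indistinguishable from a lattice. \emph{Forum Math. Sigma} 4
  (2016).

\bibitem{bm} M.~Burger, S.~Mozes. Lattices in product of trees.
  \emph{Publ. Math. IH\'ES} 92 (2000).

\bibitem{dymarz} T.~Dymarz. Envelopes of certain solvable groups.
  \emph{Comment. Math. Helv.} 90 (2015).

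\bibitem{georgakopoulos} A.~Georgakopoulos. On covers of graphs by Cayley
  graphs. \emph{European J. Combin.} 64 (2017).

\bibitem{hall} P.~Hall. Finiteness conditions for soluble groups.
  \emph{Proc. London Math. Soc.} (3) 4 (1954).

\bibitem{jat} A.~V.~Jategaonkar. Integral group rings of
  polycyclic-by-finite groups. \emph{J. Pure Appl. Algebra} 4 (1974).

\bibitem{ks} B.~Kitchens, K.~Schmidt. Automorphisms of compact groups.
  \emph{Ergodic Theory Dynam. Systems} 9 (1989).

\bibitem{leighton} F.~T.~Leighton. Finite common coverings of graphs.
  \emph{J. Combin. Theory Ser.~B} 33 (1982).

\bibitem{loeh} C.~L\"oh. Which finitely generated Abelian groups admit
  isomorphic Cayley graphs? \emph{Geom. Dedicata} 164 (2013).

\bibitem{mssw} A.~Margolis, S.~Shepherd, E.~Stark, D.~Woodhouse. Graphically
  discrete groups and rigidity. Preprint, 2023.

\bibitem{mmv} D.~W.~Morris, J.~Morris, G.~Verret. Isomorphisms of Cayley
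  graphs on nilpotent groups. \emph{New York J. Math.} 22 (2016);
  arXiv:1603.01883.

\bibitem{nt} E.~A.~Neganova, V.~I.~Trofimov. Symmetrical extensions of
  graphs. \emph{Izv. Math.} 78 (2014).

\bibitem{rose} J.~E.~Roseblade. Applications of the Artin--Rees lemma to
  group rings. \emph{Symposia Math.} 17 (1976).

\bibitem{dlst} M.~de~la~Salle, R.~Tessera. Characterizing a
  vertex-transitive graph by a large ball. \emph{J. Topol.} 12 (2019).

\bibitem{schmidt} K.~Schmidt. \emph{Dynamical Systems of Algebraic Origin}.
  Birkh\"auser, 1995.

\bibitem{segal} D.~Segal. \emph{Polycyclic Groups}. Cambridge University
  Press, 1983.

\bibitem{st} N.~Seifter, V.~I.~Trofimov. Automorphism groups of graphs with
  quadratic growth. \emph{J. Combin. Theory Ser.~B} 71 (1997).

\bibitem{sw} Y.~Shalom, G.~A.~Willis. Commensurated subgroups of arithmetic
  groups, totally disconnected groups and adelic rigidity.
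  \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{trofimov} V.~I.~Trofimov. Graphs with polynomial growth.
  \emph{Math. USSR-Sb.} 51 (1985).

\bibitem{willis} G.~A.~Willis. Tidy subgroups for commuting automorphisms of
  totally disconnected groups: an analogue of simultaneous triangularisation
  of matrices. \emph{New York J. Math.} 10 (2004).

\end{thebibliography}

\end{document}
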